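# The primitive ideal space of an amenable groupoid crossed product

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the primitive ideal space, with its topology, of the crossed product of a separable $C^*$-algebra by an arbitrary second countable amenable locally compact Hausdorff groupoid with a Haar system. The answer is given in terms of representations of the isotropy groups and their limits. The groupoid need not be étale, and the isotropy may be discontinuous, nonabelian and of any growth. In particular, we prove the conjecture of van Wyk and Williams, and we extend Baggett's description of the unitary dual of a semidirect product from compact groups to all amenable little groups.

## 1. Introduction

Throughout, $G$ is a second countable locally compact Hausdorff groupoid with Haar system $\{\lambda^u\}$, and $(A,G,\alpha)$ is a separable groupoid dynamical system with full crossed product $A\rtimes G$. The case $A=C_0(G^{(0)})$ gives $C^*(G)$. Write $G(x)$ for the isotropy group at $x$, and put
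$$\operatorname{Stab}=\coprod_{x\in G^{(0)}}\big(A(x)\rtimes G(x)\big)^\wedge .$$
Induction maps $\operatorname{Stab}$ to $\operatorname{Prim}(A\rtimes G)$. The Mackey machine aims to describe $\operatorname{Prim}(A\rtimes G)$ through this map.

### Previous results

The map is known to be onto in the following cases:

- for actions of amenable groups (the Effros–Hahn conjecture [EH], proved in [Sa, GR]);
- for $C^*(G)$ with $G$ amenable ([IW1], building on [Re]);
- when $G$ is regular, that is, has locally closed orbits [Go1, Theorem 4.1].

These theorems do not say when two induced ideals coincide, or what the topology is. That has been determined only under extra hypotheses. The main cases are:

- continuously varying isotropy, by Glimm [Gl] and, for crossed products by regular groupoids and for groupoid algebras, by Goehle [Go2];
- stabilizers contained in one abelian group, by Williams [Wi1];
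- compact extensions of abelian groups, by Baggett [Ba], and proper actions, by Echterhoff and Emerson [EE];
- abelian isotropy, when the isotropy has only jump discontinuities or $G$ is proper modulo its isotropy, by van Wyk and Williams [vWW];
- $C^*(G)$ for amenable *étale* $G$ whose isotropy groups are abelian, or belong to a certain class containing the groups of local polynomial growth, by Christensen and Neshveyev [CN1, CN2].

General answers were conjectured in [Ba, Conjecture 2] and, for abelian isotropy, in [vWW]. The problem has remained open even for amenable étale groupoids; see the introduction of [CN3].

### Results

Let $\widehat D$ be Fell's space of pairs $(S,\rho)$, where $S$ is a closed subgroup of some $G(y)$ and $\rho$ is an irreducible representation of $A(y)\rtimes S$. Its topology is recalled in §2. It contains $\operatorname{Stab}$, and $G$ acts on it by conjugation. For $\Omega\subset\operatorname{Stab}$, the symbol $\overline\Omega$ denotes the closure in $\widehat D$. We write $\prec$ for weak containment.

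Let $N_x$ be the intersection of all subgroups of $G(x)$ that are limits of isotropy groups. It is a closed normal subgroup of $G(x)$. Call $x$ **tame** if $G(x)/N_x$ is amenable. Thus $x$ is tame if $G(x)$ is amenable, and also if the isotropy is continuous at $x$. Every unit of an amenable groupoid is tame [ADR, Proposition 5.1.1].

**Theorem A.** *Let $x$ be tame and let $\pi$ be an irreducible representation of $A(x)\rtimes G(x)$.*

1. *Let $\Omega\subset\operatorname{Stab}$ be $G$-invariant. Then $\operatorname{Ind}\pi$ lies in the closure of $\operatorname{Ind}\Omega$ if and only if there is $(S,\rho)\in\overline\Omega$ with*
$$S\subset G(x)\qquad\text{and}\qquad \pi\prec\operatorname{Ind}_S^{G(x)}\rho. \tag{$*$}$$
2. *Let $\pi_n\in\operatorname{Stab}$. Then $\operatorname{Ind}\pi_n\to\operatorname{Ind}\pi$ if and only if every subsequence has a further subsequence $(\pi_{n_k})$ with conjugates $\gamma_k\pi_{n_k}$ converging in $\widehat D$ to a pair satisfying $(*)$.*

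For any $\Omega\subset\operatorname{Stab}$, let $\Omega^\sharp$ be the set of $(x,\pi)\in\operatorname{Stab}$ such that $(*)$ holds for some $(S,\rho)\in\overline\Omega$. We have $\Omega\subset\Omega^\sharp$, and $\sharp$ preserves finite unions. So the sets with $\Omega^\sharp=\Omega$ are the closed sets of a topology on $\operatorname{Stab}$. We always give $\operatorname{Stab}$ this topology.

**Theorem B.** *If every unit is tame, then $\pi\mapsto\ker\operatorname{Ind}\pi$ is continuous and open onto its image, and it identifies the $T_0$-ization $(\operatorname{Stab}/G)^{T_0}$ with that image. If $G$ is amenable, it induces a homeomorphism*
$$(\operatorname{Stab}/G)^{T_0}\;\cong\;\operatorname{Prim}(A\rtimes G).$$
*If $G$ is regular and every unit is tame, induction gives a homeomorphism $\operatorname{Stab}/G\cong(A\rtimes G)^\wedge$.*

So for amenable $G$, the ideals of $A\rtimes G$ correspond bijectively to the invariant sets $\Omega=\Omega^\sharp$. When the isotropy is continuous, $\Omega^\sharp=\overline\Omega$ and we recover the main theorem of [Go2].

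Surjectivity in Theorem B requires the Effros–Hahn theorem with arbitrary coefficients. We give a short proof that uses no cross sections.

**Theorem C.** *If $G$ is amenable, every primitive ideal of $A\rtimes G$ equals $\ker\operatorname{Ind}\pi$ for some $\pi\in\operatorname{Stab}$.*

In §6 we derive the consequences for [vWW] and [Ba], and show that tameness cannot be dropped. As an illustration, we also obtain a short proof of the Leptin–Ludwig theorem.

The idea behind Theorem A is that amenability at the single point $x$ forces norms in nearby induced representations to be almost attained on a fixed compact part of the coset space. Compactly localized norms pass to limits in $\widehat D$. This is modelled on operator norm localization and limit operators in coarse geometry [CTWY, ŠW].

## 2. Preliminaries

Put $G_u=s^{-1}(u)$ and $G^u=r^{-1}(u)$, and let $\lambda_u$ be the image of $\lambda^u$ under inversion. The maps $r,s$ are open. Representations are nondegenerate.

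We absorb $\alpha$ into the notation by using the Fell bundle $\mathcal B$ with fibres $\mathcal B_\gamma=A(r(\gamma))$ and operations
$$(a,\gamma)(b,\eta)=(a\alpha_\gamma(b),\gamma\eta),\qquad (a,\gamma)^*=(\alpha_\gamma^{-1}(a^*),\gamma^{-1}).$$
Then $A\rtimes G$ is the completion of the convolution algebra $\Gamma_c(G,\mathcal B)$, and its norm is dominated by the $I$-norm. Compactly supported continuous sections extend from closed subsets (the Tietze theorem, [MW2, Appendix A]).

We use the following facts about the spectrum of a separable $C^*$-algebra [Di, §§3.3–3.4]:

- it is second countable, and its closed subsets are Baire spaces;
- $\rho_n\to\rho$ if and only if $\|\rho(d)\|\le\liminf\|\rho_n(d)\|$ for all $d$ in a dense set;
- each set $\{\rho:\|\rho(d)\|\ge c\}$ with $c>0$ is compact.

### Subgroups

Let $\operatorname{Sub}(G)$ be the space of closed subgroups of $G$ with the Fell topology, and let $p(S)$ be the unit of $S$. We recall from [Wi2, §3.4] (see also [vWW, §1]) that $\operatorname{Sub}(G)$ is second countable, locally compact and Hausdorff, that $p$ is continuous and proper, and that conjugation is continuous. The group bundle $\Sigma=\{(S,t):t\in S\}$ has a Haar system $\{\beta^S\}$. Conjugation by $\gamma$ carries $\beta^S$ to $\omega(\gamma,S)\beta^{\gamma S\gamma^{-1}}$, where $\omega>0$ is continuous.

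Let $D$ be the crossed product of the pull-back of $A$ by $\Sigma$. This is Fell's subgroup algebra [Fe]. By [Go2, §1.1] it is a $C_0(\operatorname{Sub}(G))$-algebra with fibres $D_S=A(p(S))\rtimes S$. Its spectrum $\widehat D$ is therefore the set of pairs $(S,\rho)$ with $\rho\in\widehat{D_S}$. We often write $\rho$ for $(S,\rho)$ and $p(\rho)$ for $p(S)$.

For $F\subset\widehat D$ put $F_x=\{\rho\in F:p(\rho)=x\}$. The closed subspace $\widehat D_x$ is the space $\widehat D$ of the system $(A(x),G(x))$.

If $\rho=\sigma\rtimes U$ and $s(\gamma)=p(\rho)$, then $\gamma\rho=(\sigma\circ\alpha_\gamma^{-1})\rtimes U(\gamma^{-1}\cdot\gamma)$ is a representation of $D_{\gamma S\gamma^{-1}}$.

**Lemma 2.1.** *The closure of an invariant subset of $\widehat D$ is invariant.*

*Proof.* Let $(S_n,\rho_n)\to(S,\rho)$ and $s(\gamma)=p(S)$. Since $s$ is open, after passing to a subsequence there are $\gamma_n\to\gamma$ with $s(\gamma_n)=p(S_n)$. It suffices to show that $\gamma_n\rho_n\to\gamma\rho$.

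For a compactly supported continuous section $d\in D$ we have $(\gamma\rho)(d)=\rho(d^\gamma)$, where
$$d^\gamma(t)=\omega(\gamma,S)^{-1}\alpha_\gamma^{-1}\big(d(\gamma S\gamma^{-1},\gamma t\gamma^{-1})\big),\qquad t\in S .$$
Define $d^{\gamma_n}$ on $S_n$ in the same way, and extend $d^\gamma$ to a compactly supported section $d'$ on $\Sigma$. The functions $d^{\gamma_n}-d'(S_n,\cdot)$ are supported in one compact subset of $G$, and by continuity they tend to $0$ uniformly. Hence
$$\|(\gamma\rho)(d)\|=\|\rho(d')\|\le\liminf\|\rho_n(d')\|=\liminf\|(\gamma_n\rho_n)(d)\|.\qquad\square$$

### Induction and kernels

Let $S\in\operatorname{Sub}(G)$ and $y=p(S)$. The full Hilbert $D_S$-module $\mathsf X_S$ is the completion of $\Gamma_c(G_y,\mathcal B)$ for
$$(f\varphi)(\gamma)=\int_S f(\gamma t)\varphi(t^{-1})\,d\beta^S(t),\qquad \langle f,f'\rangle(t)=\int f(\gamma)^*f'(\gamma t)\,d\lambda_y(\gamma).$$
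A function $m\in C_b(G_y/S)$ acts on $\mathsf X_S$ by multiplication, with norm at most $\|m\|_\infty$. A function $h\in C_b(G^{(0)})$ acts as $h\circ r$.

An **$S$-kernel** is a continuous function $k(\gamma,\eta)\in\mathcal B_{\gamma\eta^{-1}}$ on $G_y\times G_y$ that satisfies $k(\gamma t,\eta t)=k(\gamma,\eta)$ for $t\in S$ and vanishes unless $\gamma\eta^{-1}$ lies in some compact set. Its adjoint is $k^*(\gamma,\eta)=k(\eta,\gamma)^*$. We call it **compact** if its support is compact modulo $S$. Put
$$T_kf(\gamma)=\int k(\gamma,\eta)f(\eta)\,d\lambda_y(\eta),$$
$$\|k\|_I=\max\Big(\sup_\gamma\int\|k(\gamma,\eta)\|\,d\lambda_y(\eta),\ \sup_\eta\int\|k(\gamma,\eta)\|\,d\lambda_y(\gamma)\Big).$$

Renault's equivalence theorem ([MW1, Theorem 5.5]; see [Go1, §2] and [IW2]) gives the following.

**(I1)** The map $k\mapsto T_k$ on compact kernels extends to an isomorphism of the crossed product by the groupoid $(G_y\times G_y)/S$ onto $\mathcal K(\mathsf X_S)$. In particular these $T_k$ are dense in $\mathcal K(\mathsf X_S)$, and $\|T_k\|\le\|k\|_I$.

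Inserting cutoff functions shows that $\|T_k\|\le\|k\|_I$ for every $S$-kernel.

An element $a\in\Gamma_c(G,\mathcal B)$ gives the kernel $a(\gamma\eta^{-1})$, whose operator we denote by $T_a$. For a representation $\rho$ of $D_S$ on $\mathcal H_\rho$, write $T\otimes_\rho1$ for the operator induced by $T$ on $\mathsf X_S\otimes_\rho\mathcal H_\rho$. By definition, $(\operatorname{Ind}\rho)(a)=T_a\otimes_\rho1$.

Letting $S$ vary, the same formulas define a Hilbert $D$-module $\mathsf X$. It is the completion of the compactly supported sections $f(\gamma,S)$, where $s(\gamma)=p(S)$, and its fibres are the $\mathsf X_S$. It is the induction module of the closed subgroupoid $\Sigma\subset G\ltimes\operatorname{Sub}(G)$, so the equivalence theorem applies again:

**(I2)** A jointly continuous family of kernels $k(\gamma,\eta,S)$, with support compact modulo $\Sigma$, defines an operator $T\in\mathcal K(\mathsf X)$. Since the spectrum of $\mathcal K(\mathsf X)$ embeds as an open subset of $\widehat D$, the set $\{\rho\in\widehat D:\|T\otimes_\rho1\|\ge c\}$ is compact for every $c>0$.

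Rieffel induction preserves weak containment [RW]. Applied to $\mathsf X$, this gives:

**(I3)** If $F\subset\widehat D$ and $\rho\in\overline F$, then $\operatorname{Ind}\rho\prec\operatorname{Ind}F$.

Finally, we use induction in stages [IW2].

**(I4)** Let $S\subset H=G(x)$. The map $f\otimes(\varphi\otimes v)\mapsto f\varphi\otimes v$, for $\varphi\in\Gamma_c(H,\mathcal B)$, is a unitary equivalence $\operatorname{Ind}(\operatorname{Ind}_S^H\rho)\cong\operatorname{Ind}\rho$. Since $T_k(f\varphi)=(T_kf)\varphi$, it carries $T_k\otimes_{\operatorname{Ind}_S^H\rho}1$ to $T_k\otimes_\rho1$ for every $H$-kernel $k$.

We say that a vector in the space of $\operatorname{Ind}\rho$ is **carried by** $K\subset G$ if it is a finite sum of tensors $f\otimes v$ in which each $f\in\Gamma_c(G_y,\mathcal B)$ vanishes off $KS$.

For $\gamma\in G_y$, right translation $f\mapsto f(\cdot\,\gamma)$ gives, up to a positive scalar, a unitary equivalence $\operatorname{Ind}\rho\cong\operatorname{Ind}(\gamma\rho)$. It takes vectors carried by $K$ to vectors carried by $K\gamma^{-1}$.

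## 3. Localization near an orbit

Fix $x\in G^{(0)}$ and put $H=G(x)$. The orbit of $x$ need not be locally closed, so we work with its compact pieces $Y=r(C)$, where $C\subset G_x$ is compact. Note that $\gamma\in G_x$ has $r(\gamma)\in Y$ if and only if $\gamma\in CH$.

**Lemma 3.1.** *Let $k$ be a self-adjoint compact $H$-kernel that vanishes off $CH\times CH$. Choose $h_n\in C_c(G^{(0)})$ with*
$$0\le h_n\le1,\qquad h_n|_Y=1,\qquad h_nh_{n+1}=h_{n+1},\qquad \textstyle\bigcap_n\operatorname{supp}h_n=Y.$$
*There is $a=a^*\in\Gamma_c(G,\mathcal B)$ such that the elements $a_n=h_nah_n$ have the following property. For each compact $K\subset G$ there are numbers $\epsilon_n\to0$ with*
$$\|m\,(T_{a_n}-T_k)\|\le\epsilon_n\quad\text{on }\mathsf X_S$$
*for every closed subgroup $S\subset H$ and every $m\in C_c(G_x/S)$ with $0\le m\le 1$ that vanishes off $KS$. In particular, $T_{a_n}\to T_k$ strongly on $\mathsf X_H$.*

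*Proof.* The map $(\gamma,t,\eta)\mapsto\gamma t\eta^{-1}$ is a proper surjection from $C\times H\times C$ onto the closed set $G|_Y=r^{-1}(Y)\cap s^{-1}(Y)$. Therefore
$$a(\gamma\eta^{-1})=k(\gamma,\eta),\qquad \gamma,\eta\in CH,$$
defines a continuous compactly supported section on $G|_Y$. Extend it to $G$ and take the self-adjoint part. Put $E=\operatorname{supp}a$.

Consider $\delta_n(\gamma,\eta)=\|a_n(\gamma\eta^{-1})-k(\gamma,\eta)\|$ on $G_x\times G_x$. It vanishes on $CH\times CH$, and elsewhere it equals $h_n(r(\gamma))h_n(r(\eta))\|a(\gamma\eta^{-1})\|$. So the $\delta_n$ are upper semicontinuous, $H$-invariant, zero unless $\gamma\eta^{-1}\in E$, and decrease pointwise to $0$.

The set $\{(\gamma,\eta):\gamma\in KH,\ \gamma\eta^{-1}\in E\}$ is compact modulo $H$. By Dini's theorem, $\delta_n\to0$ uniformly on it. Let $\epsilon_n$ be the supremum of $\delta_n$ on this set, multiplied by $\sup_u\lambda^u(E)$. Since $E=E^{-1}$, the $I$-norm bound gives the estimate.

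For the last assertion, take adjoints, and choose $m=1$ on the support of a given $f\in\Gamma_c(G_x,\mathcal B)$. The operators $T_{a_n}$ are bounded by $\|a\|_I$. $\square$

The lemma shows that an operator intertwining two representations induced from $H$ also intertwines the corresponding representations of $\mathcal K(\mathsf X_H)$. Moreover, the spectral measure of $C_0(G^{(0)})$ in such a representation is carried by the orbit of $x$. By Morita equivalence we recover two familiar facts:

**(I5)** A representation $\pi$ of $D_H$ is irreducible if and only if $\operatorname{Ind}\pi$ is. Two points of $\operatorname{Stab}$ induce equivalent representations if and only if they are conjugate.

We next construct a Reiter function near $Y$. For a closed subgroup $S\subset G(u)$ let
$$V_S=\operatorname{span}\{\psi(t\,\cdot)-\psi:\ t\in S,\ \psi\in C_c(G^u)\}\subset L^1(\lambda^u).$$
For $\theta\in C_c(G)$ and $s(g)=p(S)$ put
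$$e_\theta(g,S)=\operatorname{dist}_{L^1(\lambda^{s(g)})}\big(\theta(g\,\cdot)-\theta,\ V_S\big).$$

The function $e_\theta$ is upper semicontinuous. Indeed, let $(g_n,S_n)\to(g,S)$, and take $v=\sum_i(\psi_i(t_i\cdot)-\psi_i)\in V_S$. Extend the $\psi_i$ to elements of $C_c(G)$, and choose $t_{i,n}\in S_n$ with $t_{i,n}\to t_i$. This gives $v_n\in V_{S_n}$, and continuity of the Haar system gives $\|\theta(g_n\cdot)-\theta-v_n\|_1\to\|\theta(g\,\cdot)-\theta-v\|_1$.

**Standing hypothesis** (through Theorem 4.3). *The set $\mathcal S\subset\operatorname{Sub}(G)$ is closed and conjugation invariant. There is a closed normal subgroup $N\subset H$, with $H/N$ amenable, that is contained in every $S\in\mathcal S$ with $p(S)=x$.*

**Lemma 3.2.** *Let $Y=r(C)$ be as above, let $E\subset G$ be compact, and let $\delta>0$. There are $\theta\in C_c(G)^+$ and an open set $U\supset Y$ such that:*

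1. *$\int\theta\,d\lambda^u\le1$ for all $u$, with equality for $u\in U$;*
2. *$e_\theta(g,S)<\delta$ whenever $g\in E\cap G|_U$, $S\in\mathcal S$ and $p(S)=s(g)$.*

*Proof.* Choose $c\in C_c(G_x)^+$ with $\int_Hc(\gamma t)\,d\beta^H(t)=1$ for $\gamma\in CH$, and let $C'=\operatorname{supp}c$. The set $Q=H\cap C'^{-1}EC'$ is compact.

The space $L^1(H/N)$ is the isometric quotient of $L^1(H)$ by the closed span of the functions $\chi(n\,\cdot)-\chi$, with $n\in N$ and $\chi\in C_c(H)$. So Reiter's condition for $H/N$ gives a probability density $\varphi\in C_c(H)$ such that $\varphi(t\,\cdot)-\varphi$ is within $\delta/2$ of that span for all $t\in Q$.

Take a probability density $\psi_0\in C_c(G^x)$ and put $\psi=\int_H\varphi(t)\psi_0(t^{-1}\cdot)\,d\beta^H(t)$. The map $\varphi\mapsto\psi$ is an $H$-equivariant $L^1$-contraction. Hence $\psi$ is a probability density and
$$\operatorname{dist}(\psi(t\,\cdot)-\psi,V_N)\le\delta/2\qquad(t\in Q).\tag{3.1}$$

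For $\eta\in G_x$ put $\psi_\eta=\psi(\eta^{-1}\cdot)\in C_c(G^{r(\eta)})$. Define $\theta$ on $r^{-1}(Y)$ by
$$\theta|_{G^{r(\gamma)}}=\int_Hc(\gamma t)\,\psi_{\gamma t}\,d\beta^H(t),\qquad\gamma\in CH.$$
The right side depends only on $\gamma H$ and is a probability density. The function $\theta$ has compact support. It is continuous because multiplication $C\times G^x\to r^{-1}(Y)$ is a proper surjection.

Extend $\theta$ to an element of $C_c(G)^+$, and divide it by $\max(\frac12,\int\theta\,d\lambda^{r(\cdot)})$. This changes nothing over $Y$, and it gives (1) on a neighbourhood of $Y$.

Now let $g\in E\cap G|_Y$, and let $S\in\mathcal S$ have unit $s(g)$. On $G^{s(g)}$, the function $\theta$ is an average of functions $\psi_\eta$ with $\eta\in C'$. Likewise $\theta(g\,\cdot)$ is an average of functions $\psi_{g^{-1}\eta'}$ with $\eta'\in C'$. For such $\eta,\eta'$ we have $t=\eta'^{-1}g\eta\in Q$ and
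$$\psi_{g^{-1}\eta'}-\psi_\eta=\big(\psi(t\,\cdot)-\psi\big)(\eta^{-1}\cdot).$$
Since $\mathcal S$ is invariant, $\eta N\eta^{-1}\subset S$. By (3.1), this difference is within $\delta/2$ of $V_S$. Averaging gives $e_\theta(g,S)\le\delta/2$.

The set $\{(g,S):g\in E,\ S\in\mathcal S,\ p(S)=s(g),\ e_\theta(g,S)\ge\delta\}$ is compact, by semicontinuity and properness of $p$. We have shown that its image under $(g,S)\mapsto(r(g),s(g))$ misses $Y\times Y$. So it misses $U\times U$ for a small enough open $U\supset Y$. $\square$

**Lemma 3.3 (norm localization).** *With $E,\delta,\theta,U$ as above, put $K=\operatorname{supp}\theta$. Let $b=b^*\in\Gamma_c(G,\mathcal B)$ be supported in $E\cap G|_U$. Let $(S,\rho)\in\widehat D$ with $S\in\mathcal S$, and suppose that*
$$\|(\operatorname{Ind}\rho)(b)\|>c+\delta\|b\|_I,\qquad c>0 .$$
*Then for some conjugate $\rho'$ of $\rho$ there is a unit vector $\xi'$, carried by $K$, with $|\langle(\operatorname{Ind}\rho')(b)\xi',\xi'\rangle|>c$.*

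*Proof.* Let $y=p(S)$. Choose a Bruhat function $w$ on $G_y$ (see [Go2, §2.2]). Thus $w\ge0$ is continuous, $\int_Sw(\zeta t)\,d\beta^S(t)=1$ for all $\zeta$, and $\operatorname{supp}w\cap K'S$ is compact for every compact $K'$. Put $d\sigma=w\,d\lambda_y$.

For $\varphi\in C_c(G^y)$ let $\bar\varphi(\zeta)=\int_S\varphi(t\zeta^{-1})\,d\beta^S(t)$. The substitution $\zeta\mapsto\zeta t$ gives $\int\bar\varphi\,d\sigma=\int\varphi\,d\lambda^y$. So $\varphi\mapsto\bar\varphi$ is a contraction from $L^1(\lambda^y)$ to $L^1(\sigma)$. It vanishes on $V_S$.

For $\zeta,\gamma\in G_y$ define
$$m_\zeta(\gamma)=\Big(\int_S\theta(\gamma t\zeta^{-1})\,d\beta^S(t)\Big)^{1/2}.$$
This function is jointly continuous. Each $m_\zeta$ lies in $C_c(G_y/S)$ and vanishes off $K\zeta S$. The previous paragraph gives
$$\int m_\zeta(\gamma)^2\,d\sigma(\zeta)=\int\theta\,d\lambda^{r(\gamma)},$$
$$\int|m_\zeta(\gamma)^2-m_\zeta(\eta)^2|\,d\sigma(\zeta)\le\operatorname{dist}\big(\theta(\gamma\,\cdot)-\theta(\eta\,\cdot),V_S\big)=e_\theta(\gamma\eta^{-1},\eta S\eta^{-1}).$$
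The last equality is left translation by $\eta$.

Put $\kappa(\gamma,\eta)=\int m_\zeta(\gamma)m_\zeta(\eta)\,d\sigma(\zeta)$. This is continuous and $\kappa(\gamma,\gamma)\le 1$. If $b(\gamma\eta^{-1})\ne0$, then $\kappa(\gamma,\gamma)=\kappa(\eta,\eta)=1$, and hence
$$0\le1-\kappa(\gamma,\eta)=\tfrac12\int\big(m_\zeta(\gamma)-m_\zeta(\eta)\big)^2d\sigma(\zeta)\le\delta .$$
Therefore $\|T_{\kappa b}-T_b\|\le\delta\|b\|_I$.

Since $b$ is self-adjoint, there is a unit vector $\xi\in\Gamma_c(G_y,\mathcal B)\odot\mathcal H_\rho$ with $|\langle(\operatorname{Ind}\rho)(b)\xi,\xi\rangle|>c+\delta\|b\|_I$. By Fubini's theorem,
$$\Big|\int\langle(\operatorname{Ind}\rho)(b)\,m_\zeta\xi,m_\zeta\xi\rangle\,d\sigma(\zeta)\Big|=|\langle(T_{\kappa b}\otimes_\rho1)\xi,\xi\rangle|>c,\qquad\int\|m_\zeta\xi\|^2d\sigma(\zeta)\le1 .$$
So $|\langle(\operatorname{Ind}\rho)(b)m_\zeta\xi,m_\zeta\xi\rangle|>c\|m_\zeta\xi\|^2$ for some $\zeta$. The vector $m_\zeta\xi$ is then nonzero, and it is carried by $K\zeta$. Normalize it and transport it to $\rho'=\zeta\rho$. $\square$

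## 4. The topology

**Proposition 4.1.** *Let $F_1\supset F_2\supset\cdots$ be closed invariant subsets of $\widehat D$ whose subgroups all lie in $\mathcal S$, and put $F=\bigcap_nF_n$. Let $\pi$ be a representation of $D_H$ with $\operatorname{Ind}\pi\prec\operatorname{Ind}F_n$ for all $n$. Then*
$$\pi\prec\{\operatorname{Ind}_S^H\rho:(S,\rho)\in F_x\}.$$

*Proof.* By (I1), (I4) and the Rieffel correspondence between the ideals of $D_H$ and of $\mathcal K(\mathsf X_H)$, it suffices to prove
$$c:=\|T_k\otimes_\pi1\|\le\sup_{\rho\in F_x}\|T_k\otimes_\rho1\|\tag{4.1}$$
for every self-adjoint compact $H$-kernel $k$ with $c>0$.

Fix $0<\epsilon<c/3$. Take $Y,h_n,a,a_n$ from Lemma 3.1. Apply Lemma 3.2 with $E=\operatorname{supp}a$ and $\delta\|a\|_I<\epsilon$. This gives $U$ and $K=\operatorname{supp}\theta$.

*Step 1: localize.* By Lemma 3.1, $(\operatorname{Ind}\pi)(a_n)\to T_k\otimes_\pi1$ strongly. So for large $n$ we have $\|(\operatorname{Ind}\pi)(a_n)\|>c-\epsilon$, and also $\operatorname{supp}h_n\subset U$. By weak containment there is $\rho_n\in F_n$ with $\|(\operatorname{Ind}\rho_n)(a_n)\|>c-\epsilon$.

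Since $\|a_n\|_I\le\|a\|_I$, Lemma 3.3 applies. After replacing $\rho_n$ by a conjugate, we get a unit vector $\xi_n$ carried by $K$ with
$$|\langle(\operatorname{Ind}\rho_n)(a_n)\xi_n,\xi_n\rangle|>c-2\epsilon.\tag{4.2}$$

*Step 2: move the base points to $x$.* By (4.2), $h_n\xi_n\neq0$. So there is $g_n\in K$ with $s(g_n)=p(\rho_n)$ and $r(g_n)\in\operatorname{supp}h_n$. Along a subsequence, $g_n\to g$ with $r(g)\in Y$. Thus $p(\rho_n)$ converges to the point $s(g)$, which lies in the orbit of $x$.

Choose an arrow $\gamma$ from $s(g)$ to $x$. Along a further subsequence, there are $\gamma_n\to\gamma$ with $s(\gamma_n)=p(\rho_n)$. Replace $\rho_n$ by $\gamma_n\rho_n$ and transport $\xi_n$. Now $p(\rho_n)\to x$, inequality (4.2) still holds, and all the $\xi_n$ are carried by one compact set $K_1$.

*Step 3: pass to the limit.* Choose $f\in C_c(G)^+$ strictly positive on $K_1$. The continuous function $\int_Sf(\gamma t)\,d\beta^S(t)$ is strictly positive on the compact set of pairs $(\gamma,S)$ with $\gamma\in K_1$ and $p(S)=s(\gamma)$. After scaling $f$, it is at least $1$ there. Put
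$$m(\gamma,S)=\min\Big(1,\int_Sf(\gamma t)\,d\beta^S(t)\Big).$$
Then $m(\cdot,S)$ equals $1$ on $K_1S$ and vanishes off $(\operatorname{supp}f)S$. By Lemma 3.1 we can fix $j$ such that
$$\|m(\cdot,S)(T_{a_j}-T_k)\|<\epsilon\quad\text{on }\mathsf X_S,\text{ for all closed }S\subset H.\tag{4.3}$$

The kernels $m(\gamma,S)a_j(\gamma\eta^{-1})$ have support compact modulo $\Sigma$, so they define $T\in\mathcal K(\mathsf X)$. For $n>j$ we have $a_n=h_na_jh_n$, and $m$ fixes $h_n\xi_n$. Hence
$$\langle(T\otimes_{\rho_n}1)h_n\xi_n,h_n\xi_n\rangle=\langle(\operatorname{Ind}\rho_n)(a_n)\xi_n,\xi_n\rangle .$$
By (4.2), $\rho_n$ lies in $\{\rho:\|T\otimes_\rho1\|\ge c-2\epsilon\}$. This set is compact by (I2), so it contains a cluster point $\rho$ of $(\rho_n)$.

The $F_n$ are closed and decreasing, and $p(\rho_n)\to x$. Therefore $\rho\in F_x$. By (4.3),
$$\|T_k\otimes_\rho1\|\ge\|mT_k\otimes_\rho1\|\ge c-3\epsilon.$$
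This proves (4.1). $\square$

We now replace the family $F_x$ by a single pair.

**Lemma 4.2.** *Let a group act by homeomorphisms on a second countable space whose closed subsets are Baire. Let $\mathcal M$ be a nonempty family of nonempty closed invariant sets with two properties:*

- *the intersection of a decreasing sequence in $\mathcal M$ lies in $\mathcal M$;*
- *if a union of two closed invariant sets lies in $\mathcal M$, then so does one of them.*

*Then $\mathcal M$ has a minimal element, and that element is the closure of an orbit.*

*Proof.* By second countability, the intersection of a chain of closed sets is the intersection of a decreasing sequence from the chain. So Zorn's lemma gives a minimal $Z\in\mathcal M$.

The set $Z$ is not a union of two proper closed invariant subsets. Hence every nonempty relatively open invariant subset of $Z$ is dense. Take a countable base of nonempty open subsets of $Z$. By the Baire property their saturations have a common point, and its orbit is dense. $\square$

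**Theorem 4.3.** *In Proposition 4.1, suppose that $\pi$ is irreducible. Then $\pi\prec\operatorname{Ind}_S^H\rho$ for a single pair $(S,\rho)\in F_x$.*

*Proof.* Let $\mathcal M$ be the family of closed $H$-invariant sets $Z\subset F_x$ with $\pi\prec\{\operatorname{Ind}_S^H\rho:(S,\rho)\in Z\}$. Proposition 4.1 gives $F_x\in\mathcal M$.

The standing hypothesis also holds for the system $(A(x),H)$ and the set $\mathcal S\cap\operatorname{Sub}(H)$. Proposition 4.1 for this system says that $\mathcal M$ is closed under intersections of decreasing sequences. The second property in Lemma 4.2 holds because $\ker\pi$ is prime.

So $\mathcal M$ contains the closure of the $H$-orbit of some $(S,\rho)$. Conjugate pairs induce equivalent representations. By (I3) for $H$, it follows that $\pi\prec\operatorname{Ind}_S^H\rho$. $\square$

**Proof of Theorem A.** Let $\mathcal S$ be the closure of $\{G(u):u\in G^{(0)}\}$. It is invariant because conjugation is continuous and $s$ is open. This also shows that $N_x$ is normal. Since $x$ is tame, the standing hypothesis holds with $N=N_x$.

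(1) If $\rho\in\overline\Omega$ satisfies $(*)$, then $\operatorname{Ind}\pi\prec\operatorname{Ind}\rho\prec\operatorname{Ind}\Omega$ by (I4) and (I3). The converse is Theorem 4.3 with every $F_n=\overline\Omega$, which is invariant by Lemma 2.1.

(2) If the condition holds, the same argument puts $\operatorname{Ind}\pi$ in the closure of every subsequence of $(\operatorname{Ind}\pi_n)$. So the sequence converges to $\operatorname{Ind}\pi$.

Conversely, assume convergence, pass to any subsequence, and relabel. Apply Theorem 4.3 to $F_k=\overline{\bigcup_{n\ge k}G\pi_n}$. We get $\rho\in\bigcap_kF_k$ satisfying $(*)$. Since $\widehat D$ is first countable, there are $n_1<n_2<\cdots$ and $\gamma_k$ with $\gamma_k\pi_{n_k}\to\rho$. $\square$

**Proof of Theorem B.** Write $\Psi(\pi)=\ker\operatorname{Ind}\pi$. If $\Omega$ is the preimage of a closed set, then $\Omega$ is invariant, and $\Omega^\sharp=\Omega$ by Theorem A. So $\Psi$ is continuous.

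Let $O\subset\operatorname{Stab}$ be open, and let $\Omega$ be the complement of $G\cdot O$. By Theorem A, $\Omega^\sharp=\Psi^{-1}(\overline{\Psi(\Omega)})$, which is invariant. It misses $O$, because $\Omega$ lies in the closed set $\operatorname{Stab}\setminus O$. Hence $\Omega^\sharp=\Omega$. It follows that $\Psi(O)=\Psi(\operatorname{Stab})\setminus\overline{\Psi(\Omega)}$ is relatively open.

The same argument shows that the closed invariant sets are exactly the preimages of closed sets. Since $\operatorname{Prim}(A\rtimes G)$ is $T_0$, the map $\Psi$ identifies $(\operatorname{Stab}/G)^{T_0}$ with its image.

For amenable $G$, the image is everything by Theorem C, proved below. For regular $G$, the map $\operatorname{Stab}/G\to(A\rtimes G)^\wedge$ is injective by (I5) and surjective by [Go1, Theorem 4.1]. Both topologies are pulled back from $\operatorname{Prim}(A\rtimes G)$, so this map is a homeomorphism. $\square$

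## 5. Proof of Theorem C

As in [Sa, GR, Re, IW1], we compare an irreducible representation with its tensor product with the regular representation of the orbit relation. A martingale formula replaces the local cross sections of Gootman and Rosenberg.

For finite measures $\nu,\nu'$ on a standard Borel space, the Hellinger integral is
$$\langle\sqrt\nu,\sqrt{\nu'}\rangle=\int\Big(\frac{d\nu}{d\sigma}\frac{d\nu'}{d\sigma}\Big)^{1/2}d\sigma,$$
where $\sigma$ is any dominating measure. Let $\mathcal P_n$ be a refining sequence of finite partitions that generates the Borel sets. Martingale convergence with $\sigma=\nu+\nu'$ gives the classical formula
$$\langle\sqrt\nu,\sqrt{\nu'}\rangle=\lim_n\sum_{B\in\mathcal P_n}\nu(B)^{1/2}\nu'(B)^{1/2}.\tag{5.1}$$

Let $L$ be an irreducible representation of $A\rtimes G$. By the disintegration theorem [MW1, §7], it is the integrated form of a covariant representation $(\mu,\mathcal H_u,\pi_u,U_g)$:
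$$\langle L(a)\xi,\eta\rangle=\iint\big\langle\pi_{r(g)}(a(g))U_g\xi(s(g)),\eta(r(g))\big\rangle\,\Delta(g)^{-1/2}\,d\lambda^u(g)\,d\mu(u).\tag{5.2}$$
Replacing $a$ by its pointwise products with functions in $C_c(G)$ gives the following criterion, valid for any integrated form.

**(†)** A decomposable operator $(z_u)$ lies in the commutant if and only if, for each $a$, we have $z_{r(g)}\pi_{r(g)}(a(g))U_g=\pi_{r(g)}(a(g))U_gz_{s(g)}$ for almost every $g$.

**The orbit bundle.** The image under $s$ of the measure class of $\lambda^u$ is a quasi-invariant class carried by the orbit $[u]$, and it depends only on $[u]$. Let $\sigma_u$ be a finite measure in this class. Let $\mathcal L_u$ be the Hilbert space of half-densities $\varphi\sqrt{\sigma_u}$ with $\varphi\in L^2(\sigma_u)$. This space depends only on $[u]$.

For $\theta\in C_c(G)^+$ put $\nu_u^\theta=s_*(\theta\lambda^u)$ and $v^\theta(u)=\sqrt{\nu^\theta_u}\in\mathcal L_u$. Replacing $\theta$ by $(\varphi^2\circ s)\theta$, with $\varphi\in C_c(G^{(0)})^+$, multiplies $v^\theta(u)$ by $\varphi$. So the vectors $v^\theta(u)$ are total in $\mathcal L_u$, and a countable dense set of $\theta$ suffices. By (5.1), $\langle v^\theta(u),v^{\theta'}(u')\rangle$ is Borel in $(u,u')$. Thus $(\mathcal L_u)$ is a Borel Hilbert bundle, and the identity maps $\mathcal L_{s(g)}\to\mathcal L_{r(g)}$ form a Borel unitary representation of $G$.

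Let $L'$ be the integrated form of $(\mu,\ \mathcal H_u\otimes\mathcal L_u,\ \pi_u\otimes1,\ U_g\otimes1)$.

**Step 1: $\ker L'=\ker L$.** The functional $\phi(a)=\langle L'(a)(\xi\otimes v^\theta),\xi\otimes v^\theta\rangle$ is given by (5.2) with $\eta=\xi$ and with the extra factor
$$\kappa_\theta(g)=\langle v^\theta(s(g)),v^\theta(r(g))\rangle .$$
Put $m_B(u)=\nu_u^\theta(B)^{1/2}$. Then $\sum_{B\in\mathcal P_n}m_B(u)^2=\int\theta\,d\lambda^u$ is bounded. By (5.1) and dominated convergence,
$$\phi(a)=\lim_n\sum_{B\in\mathcal P_n}\langle L(a)\,m_B\xi,m_B\xi\rangle$$
for $a\in\Gamma_c(G,\mathcal B)$. These functionals are uniformly bounded, so the formula holds on all of $A\rtimes G$. Hence $\phi$ vanishes on $\ker L$. The vectors $\xi\otimes v^\theta$ are total, so $\ker L\subset\ker L'$.

Amenability [ADR, §2.2] provides $\theta_n\in C_c(G)^+$ with
$$1\ge\int\theta_n\,d\lambda^u\to1,\qquad\int|\theta_n(g\zeta)-\theta_n(\zeta)|\,d\lambda^{s(g)}(\zeta)\to0$$
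for all $u$ and $g$. Since $\|\sqrt\nu-\sqrt{\nu'}\|^2\le\|\nu-\nu'\|$, we get $\kappa_{\theta_n}\to1$ pointwise and boundedly. So the vector states of $L$ are limits of vector functionals of $L'$, and $\ker L'\subset\ker L$.

**Step 2: if $I$ is an ideal with $L(I)\ne0$, then $L'|_I$ is nondegenerate.** Let $\Lambda_u$ be the representation of $C^*(G)$ on $\mathcal L_u$ obtained by integrating the trivial line bundle against $\sigma_u$. It depends only on $[u]$.

Each $\Lambda_u$ is irreducible. Indeed, an operator in its commutant commutes with $C_0(G^{(0)})$, so it is multiplication by a function $\varphi$. By (†), $\varphi\circ r=\varphi\circ s$ almost everywhere. Since $s_*\lambda^{u'}$ has the class of $\sigma_u$ for every $u'\in[u]$, the function $\varphi$ is constant almost everywhere.

For $f\in C_c(G)^+$, the coefficient $\langle\Lambda_u(f)v^\theta(u),v^{\theta'}(u)\rangle$ is the Hellinger integral on $G$ of the two measures
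$$f\cdot\int\lambda_y\,d\nu_u^\theta(y)\qquad\text{and}\qquad f\cdot\int\lambda^y\,d\nu_u^{\theta'}(y).$$
By (5.1) it is Borel in $u$. So for $f\in C_c(G)$ the field $1\otimes\Lambda_u(f)$ is measurable, and by (†) it commutes with $L'$.

Let $z$ be the projection onto the essential subspace of $L'(I)$. It lies in the centre of $L'(A\rtimes G)''$. This von Neumann algebra contains $L^\infty(\mu)$, so $z=(z_u)$ is decomposable. Also, $z_u$ commutes with $1\otimes\Lambda_u(C^*(G))$ for almost every $u$. Hence $z_u=z_u'\otimes1$.

By (†), the projection $(z_u')$ commutes with $L$, so it is $0$ or $1$. Step 1 gives $z\neq0$. Therefore $z=1$.

**Step 3: decompose $L'$.** Let $M(\varphi)$, for $\varphi\in C_0(G^{(0)})$, act by multiplication on each $\mathcal L_u$. This representation commutes with $L'$. The joint spectral measure of the usual action of $C_0(G^{(0)})$ and of $M$ is carried by the orbit relation, which is a $\sigma$-compact subset of $G^{(0)}\times G^{(0)}$.

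Decompose $L'=\int^\oplus L_t$ over a maximal abelian subalgebra of the commutant that contains the range of $M$. Almost every $L_t$ is irreducible [Di, §8.5]. The operator $M(\varphi)$ acts on the fibre at $t$ as $\varphi(x_t)$, for some measurable map $t\mapsto x_t$. So for almost every $t$, the spectral measure of $C_0(G^{(0)})$ in $L_t$ is carried by the orbit $[x_t]$.

Let $P=\ker L$. By Step 1 and separability, $P\subset\ker L_t$ almost everywhere. Take ideals $I_j$ that give a countable base of $\operatorname{Prim}(A\rtimes G)$. By Step 2, for almost every $t$ we have $L_t(I_j)\ne0$ whenever $I_j\not\subset P$. This says that $\ker L_t\subset P$.

We can therefore fix an irreducible $L_t$ that has kernel $P$ and is carried by one orbit $[x]$.

**Step 4: $L_t$ is induced.** Put $H=G(x)$. The map $(\gamma,\eta)\mapsto\gamma\eta^{-1}$ is a continuous bijective homomorphism $(G_x\times G_x)/H\to G|_{[x]}$. It is therefore a Borel isomorphism, and it preserves the Haar systems.

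Disintegrate $L_t$, pull the covariant representation back along this map, and integrate. By (I1) we obtain a representation $\Phi$ of $\mathcal K(\mathsf X_H)$. Formula (5.2) gives $L_t(a)\Phi(T_k)=\Phi(T_aT_k)$.

Every representation of $\mathcal K(\mathsf X_H)$ is equivalent to $T\mapsto T\otimes_\pi1$ for some representation $\pi$ of $D_H$. Hence $L_t\cong\operatorname{Ind}\pi$, and $\pi$ is irreducible by (I5). $\square$

## 6. Consequences

### 6.1. Abelian isotropy

Let $A=C_0(G^{(0)})$, and let all isotropy groups be abelian. Van Wyk and Williams defined a topology on $\operatorname{Stab}$ and conjectured that the following holds "in most circumstances". Even injectivity was left open in [vWW]. The étale case is in [CN1].

**Corollary 6.1.** *With their topology, induction is always a homeomorphism of $(\operatorname{Stab}/G)^{T_0}$ onto the set of induced primitive ideals of $C^*(G)$. This set is all of $\operatorname{Prim}C^*(G)$ if $G$ is amenable or regular.*

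*Proof.* For characters of abelian groups, $\chi\prec\operatorname{Ind}_S^{G(x)}\rho$ if and only if $\chi|_S=\rho$. So $(x,\chi)\in\Omega^\sharp$ exactly when a sequence in $\Omega$ converges in $\widehat D$ to some $(S,\chi|_S)$.

The topology of [vWW] is second countable. By [vWW, §3], a sequence converges in it to $(x,\chi)$ exactly when every subsequence has a further subsequence converging in $\widehat D$ to a pair of this form. So $\Omega^\sharp$ is the closure of $\Omega$ in their topology, and the two topologies agree. Now apply Theorem B. $\square$

### 6.2. Semidirect products

Let $V$ and $\Gamma$ be second countable locally compact groups, with $V$ abelian and $\Gamma$ acting on $V$. Then $C^*(V\rtimes\Gamma)=C_0(\widehat V)\rtimes\Gamma$. For $\chi\in\widehat V$ and $\tau\in\widehat{\Gamma_\chi}$, let $W(\chi,\tau)$ be Mackey's irreducible representation $\operatorname{Ind}_{V\rtimes\Gamma_\chi}^{V\rtimes\Gamma}(\chi\otimes\tau)$. Theorem A for the groupoid $\Gamma\ltimes\widehat V$ reads as follows.

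**Corollary 6.2.** *Suppose that $\Gamma_\chi$ is amenable. Then $W(\chi_n,\tau_n)\to W(\chi,\tau)$ if and only if every subsequence has a further subsequence along which, after conjugating each term by an element of $\Gamma$,*
$$\chi_n\to\chi,\qquad(\Gamma_{\chi_n},\tau_n)\to(S,\rho),\qquad\tau\prec\operatorname{Ind}_S^{\Gamma_\chi}\rho$$
*for some subgroup–representation pair $(S,\rho)$ with $\rho$ irreducible.*

Baggett [Ba] proved this criterion for compact $\Gamma$. Here nothing is assumed about $\Gamma$, its orbits, or the other little groups.

### 6.3. Tameness cannot be dropped

This example is in the spirit of [HLS]. Let $\Gamma$ be the free group on two generators, and let $\Gamma_n$ be a decreasing sequence of finite index normal subgroups with trivial intersection. Let $X$ be the one-point compactification of $\coprod_n\Gamma/\Gamma_n$. The groupoid $\Gamma\ltimes X$ is étale and regular.

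Let $\Omega$ consist of the trivial characters of the stabilizers of the points other than $\infty$. The constant unit vectors in $\ell^2(\Gamma/\Gamma_n)$ define states that converge to the trivial character at $\infty$. So that character lies in the closure of $\operatorname{Ind}\Omega$.

However, the only subgroup occurring in $\overline\Omega$ over $\infty$ is the trivial one. The trivial character of $\Gamma$ is not weakly contained in the regular representation, so $(*)$ fails.

### 6.4. The Leptin–Ludwig theorem

The result of this subsection is known: it is the subject of the monograph [LL]. We include the proof to show what the non-étale theory can do.

Let $\Gamma=\exp\mathfrak g$ be an exponential solvable Lie group. A *monomial pair* is a pair $\rho=(\exp\mathfrak s,\chi_\ell)$, where $\mathfrak s$ is a subalgebra, $\ell\in\mathfrak g^*$ vanishes on $[\mathfrak s,\mathfrak s]$, and $\chi_\ell(\exp Y)=e^{i\ell(Y)}$. Put $\operatorname{aff}\rho=\ell+\mathfrak s^\perp$. We use three classical facts (see [FL]):

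- The Kirillov–Bernat map $\ell\mapsto\pi_\ell$ gives a continuous bijection $\mathfrak g^*/\Gamma\to\widehat\Gamma$, and coadjoint orbits are locally closed.
- Each $\pi_\ell$ is induced from a monomial pair $(P,\chi_\ell)$ with $\Gamma_\ell\subset P$ and $\ell+\mathfrak p^\perp=P\ell$.
- For every monomial pair $\rho$, the representation $\operatorname{Ind}\rho$ is a direct integral of representations $\pi_{\ell'}$ with $\ell'\in\operatorname{aff}\rho$.

**Theorem (Leptin–Ludwig).** *The map $\mathfrak g^*/\Gamma\to\widehat\Gamma$ is a homeomorphism.*

*Proof.* Suppose that monomial pairs $\rho_n=(\exp\mathfrak s_n,\chi_{\ell_n})$ converge to $(S,\rho)$. Since $\exp$ is a homeomorphism, $S=\exp\mathfrak s$ with $\mathfrak s=\lim\mathfrak s_n$. Characters form a closed subset of $\widehat D$, on which convergence is pointwise. So $\rho=\chi_\ell$ is monomial. Testing on translates of a function in $C_c(\Gamma)$ gives $\rho_n(t_n)\to\rho(t)$ whenever $\exp\mathfrak s_n\ni t_n\to t$. Applied to one-parameter subgroups, this gives $\ell_n(Y_n)\to\ell(Y)$ whenever $\mathfrak s_n\ni Y_n\to Y$. Hence $\operatorname{aff}\rho_n\to\operatorname{aff}\rho$.

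For closed invariant $Z\subset\mathfrak g^*$, let $F(Z)$ be the set of monomial pairs with $\operatorname{aff}\rho\subset Z$. It is closed and invariant, and $F$ preserves intersections. By the facts above, $\operatorname{Ind}F(Z)$ is weakly equivalent to $\{\pi_{\ell'}:\ell'\in Z\}$. We must therefore show that $\pi_\ell\prec\operatorname{Ind}F(Z)$ implies $\ell\in Z$.

By Proposition 4.1 for $G=\Gamma$ and Lemma 4.2, we may shrink $Z$ so that it is minimal with this property and is the closure of an orbit $O=\Gamma\ell'$. By continuity, $\pi_\ell\prec\pi_{\ell'}=\operatorname{Ind}_P^\Gamma\chi_{\ell'}$, with $P$ as in the second fact.

Suppose that $\ell\notin O$. Then $P\ne\Gamma$. Also $\pi_\ell$ vanishes on every $a\in C^*(\Gamma)$ for which $\pi_{\ell'}(a)$ is compact, since otherwise $\pi_\ell\cong\pi_{\ell'}$.

Let $X=\Gamma/P\cup\{\infty\}$, so that $C(X)\rtimes\Gamma=C^*(\Gamma)+C_0(\Gamma/P)\rtimes\Gamma$. The representation of this algebra induced from $\chi_{\ell'}$ at the point $eP$ sends the second summand to compact operators. It therefore weakly contains $\pi_\ell$, placed at $\infty$.

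Theorem A now gives $\gamma_n$ with $\gamma_nP\to\infty$ such that $\gamma_n(P,\chi_{\ell'})\to\rho$ and $\pi_\ell\prec\operatorname{Ind}\rho$. Since $O$ is locally closed, it is homeomorphic to $\Gamma/\Gamma_{\ell'}$. So $\operatorname{aff}\rho=\lim\gamma_nP\ell'$ lies in the closed invariant set $Z\setminus O$. This contradicts minimality. Hence $\ell\in O\subset Z$. $\square$
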